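\documentclass[10pt,a4paper,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper, total={5.75in, 9in}]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}
\title[Abundance and Painlev\'e's equations]{Abundance for Foliations on Threefolds and Painlev\'e's Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{32M25, 34M55, 14E30}
\keywords{Singular holomorphic foliation, Painlev\'e equations, Kodaira dimension, Abundance}

\begin{abstract}
By the work of Brunella and McQuillan, the Hilbert modular foliations are the only foliations on projective surfaces whose Kodaira and numerical dimensions differ. We classify the foliations by curves of positive Kodaira dimension on projective threefolds for which this happens. After a finite base change, each one is birationally equivalent to the foliation of one of the six Painlev\'e equations, or of Picard's equation with a right-hand side. Conversely, we prove that all of these equations violate abundance, for all values of their parameters. This characterizes them by two birational invariants, with no hypothesis on their solutions.
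\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and results}

Let $\F$ be a singular holomorphic foliation by curves on a normal, $\QQ$-factorial, complex projective variety. We call it \emph{minimal} if its singularities are canonical and its canonical divisor $K_\F$ is nef (see Section~\ref{sec:minimal}). Its \emph{Kodaira dimension} $\kappa(\F)$ is the Iitaka dimension of $K_\F$, and its \emph{numerical dimension} $\nu(\F)$ is the largest $j$ for which $K_\F^j\not\equiv0$. Both are birational invariants, and $\kappa\leq\nu$. The foliation is \emph{abundant} if $\kappa=\nu$.

On surfaces, the classification of Brunella, McQuillan and Mendes \cite{BGF,BrPoincare,McQ,Mendes} leaves two possibilities for a minimal foliation:
\begin{itemize}
\item it is abundant; or
\item $(\kappa,\nu)=(-\infty,1)$, and it is a Hilbert modular foliation.
\end{itemize}
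On threefolds, a foliation whose leaves are not rational curves still has a minimal model, by the results of McQuillan and Panazzolo \cite{MP,McQ3}; see also Cascini and Spicer~\cite{CS}. The next problem in the classification is to find the exceptions to abundance.

Guillot and Mendes \cite{GM} discovered that three exceptional foliations of the birational geometry of surfaces are those of Chazy's reduced equations IV, V and VI. We will see that in dimension three the exceptions to abundance lead to the equations of Painlev\'e:
\begin{align*}
\mathrm{I}:\ y''&=6y^2+s,\\
\mathrm{II}:\ y''&=2y^3+sy+\alpha,\\
\mathrm{III}:\ y''&=\frac{y'^2}{y}-\frac{y'}{s}+\frac{\alpha y^2+\beta}{s}+\gamma y^3+\frac{\delta}{y},\\
\mathrm{IV}:\ y''&=\frac{y'^2}{2y}+\frac32y^3+4sy^2+2(s^2-\alpha)y+\frac{\beta}{y},\\
\mathrm{V}:\ y''&=\Big(\frac1{2y}+\frac1{y-1}\Big)y'^2-\frac{y'}{s}+\frac{(y-1)^2}{s^2}\Big(\alpha y+\frac\beta y\Big)+\frac{\gamma y}{s}+\delta\frac{y(y+1)}{y-1},\\
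\mathrm{VI}:\ y''&=\frac12\Big(\frac1y+\frac1{y-1}+\frac1{y-s}\Big)y'^2-\Big(\frac1s+\frac1{s-1}+\frac1{y-s}\Big)y'\\
&\qquad+\frac{y(y-1)(y-s)}{s^2(s-1)^2}\Big(\alpha+\frac{\beta s}{y^2}+\frac{\gamma(s-1)}{(y-1)^2}+\frac{\delta s(s-1)}{(y-s)^2}\Big).
\end{align*}
As usual, we require $(\alpha,\gamma)\neq0$ and $(\beta,\delta)\neq0$ in III, and $\delta\neq0$ in V. The excluded equations are solvable by quadratures or reduce to III.

Let $B$ be a smooth projective curve and $s$ a non-constant rational function on it. Each equation above defines a foliation on the threefold with function field $\CC(B)(y,y')$, which we call a \emph{Painlev\'e foliation}. A \emph{Picard foliation} is, similarly, the one defined by an equation
\begin{equation}\label{eq:picard}
\Big(s(1-s)\frac{\dd^2}{\dd s^2}+(1-2s)\frac{\dd}{\dd s}-\frac14\Big)\int_\infty^y\frac{\dd x}{\sqrt{x(x-1)(x-s)}}=g,\qquad g\in\CC(B),
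\end{equation}
whose unknown is a point of Legendre's elliptic curve. For $g=0$, this is a double cover of Picard's case of VI; see \cite{Manin}.

\begin{theorem}\label{thm:main}
Let $\F$ be a minimal foliation by curves on a projective threefold, with $\kappa(\F)\geq1$. If $\F$ is not abundant, then $(\kappa,\nu)=(1,2)$ and, after a finite base change of its Iitaka fibration, $\F$ is birationally equivalent over the base to a Painlev\'e or a Picard foliation.
\end{theorem}

All the foliations in this list are exceptions:

\begin{theorem}\label{thm:converse}
Every minimal model of a Painlev\'e or a Picard foliation has $(\kappa,\nu)=(1,2)$. Its Iitaka fibration is the projection onto $B$.
\end{theorem}

Painlev\'e and Gambier obtained their equations by fixing an independent variable and a form for the equation, and asking for the absence of movable critical points. Theorem~\ref{thm:main} assumes none of this. The independent variable is produced by the canonical ring, and the Painlev\'e property is part of the conclusion. Since the threefolds in the list are uniruled, we also obtain:

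\begin{corollary}
On a projective threefold that is not uniruled, every minimal foliation by curves of positive Kodaira dimension is abundant.
\end{corollary}

The exceptions with $\kappa\leq0$ are not classified here.

The closest earlier results are those of Sakai \cite{Sakai} and of Saito, Takebe and Terajima~\cite{STT}. Building on Okamoto's spaces of initial conditions \cite{Okamoto}, they start from a rational surface with a special anticanonical divisor and recover the Painlev\'e equations from its deformations. We use their classification in the last step. Our task is to show that the failure of abundance forces these surfaces to appear, or else Serre's elliptic ruled surface, and that it determines the foliation.

Section~\ref{sec:background} collects what we need about foliations and about these surfaces. In Section~\ref{sec:iitaka} we study the tangencies of a non-abundant foliation with its Iitaka fibration. Theorem~\ref{thm:main} is proved in Section~\ref{sec:identification}, and Theorem~\ref{thm:converse} in Section~\ref{sec:converse}.

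\section{Background material on foliations and surfaces}\label{sec:background}

\subsection{On minimal foliations}\label{sec:minimal}
A foliation by curves $\F$ on a normal variety $X$ is given by a non-zero rational vector field $v$, up to multiplication by rational functions. The divisor $K_\F$ is the divisor of poles of $v$ minus its divisor of zeros. A rational $1$-form restricts to a rational section of $K_\F$. Let $X$ be $\QQ$-factorial. The singularities of $\F$ are \emph{canonical} if, for every resolution $\mu:Y\to X$, the transformed foliation satisfies
\[K_{\F_Y}=\mu^*K_\F+E,\]
with $E$ effective and exceptional. The sufficiently divisible multiples of $K_{\F_Y}$ and of $K_\F$ then have the same sections.

The following facts are standard (compare \cite{MP,CS}). We include their proofs.

\begin{lemma}\label{lem:local}
Let $\F$ have canonical singularities on the $\QQ$-factorial variety $X$.
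\begin{enumerate}
\item Let $Z\subset X$ be a non-invariant prime divisor. For some $N>0$, the line bundle $N(K_\F+Z)|_Z$ has a non-zero section $\tau$ such that, at every point where $\tau\neq0$, each germ of holomorphic function on $Z$ extends uniquely to a first integral of $\F$.
\item Every exceptional divisor of a resolution of $X$ is invariant.
\end{enumerate}
\end{lemma}

\begin{proof}
Each point of $X$ has a neighborhood with a normal finite Galois cover $V$, \'etale in codimension one, on which $\F$ is generated by a holomorphic vector field $\xi$ and $Z$ has a reduced equation $z=0$. The restriction of $\xi(z)$ to $\{z=0\}$ is an intrinsic section of the pull-back of $K_\F+Z$, and a power of it descends to the section $\tau$. Where $\xi(z)\neq0$, the flow of $\xi$ identifies $V$ locally with the product of $\{z=0\}$ and a disk. Functions on $\{z=0\}$ thus extend uniquely to first integrals. By uniqueness, Galois-invariant functions have invariant extensions. This proves (1).

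Suppose that an exceptional divisor $G$ is not invariant. Lift it to a divisor over $V$, with center $W\subset V$. Since the coefficient of $G$ in $E$ is non-negative, $\xi$ has no zero along the lifted divisor, and it is generically transverse to it. Hence
\begin{equation}\label{eq:lower}
\ord\xi(\varphi)<\ord\varphi
\end{equation}
for every non-zero holomorphic function $\varphi$ vanishing on $W$. If $\varphi$ has the least possible order, then $\xi(\varphi)$ does not vanish identically on $W$. Near a general point of $W$, $V$ is therefore the product of $\{\varphi=0\}$ and a disk. As $W$ has codimension at least two, some non-zero first integral vanishes on it. This contradicts~\eqref{eq:lower}.
\end{proof}

\subsection{The Painlev\'e foliations and Sakai's surfaces}\label{sec:sakai}
By a \emph{Sakai surface} we mean a smooth rational projective surface $S$ with an effective anticanonical divisor $Q$ that is nef and satisfies $Q^2=0$ and $\kappa(Q)=0$. It is a generalized Halphen surface with $\dim|-K_S|=0$ in the terminology of \cite{Sakai}. Put $U=S\setminus Q$. The regular functions on $U$ are constant. Let $\Omega$ be a rational $2$-form with divisor $-Q$; its \emph{periods} are its integrals over $H_2(U,\ZZ)$.

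We will use the following results. They are found in \cite[\S\S5--7, Appendix~B]{Sakai} and \cite{STT}; for the spaces of initial conditions, see also \cite{Okamoto,OKSO}.
\begin{enumerate}
\item[(S1)] The periods of $\Omega$ do not all vanish.
\item[(S2)] Sakai surfaces fall into finitely many types according to $Q$. Those of the types $A$ are determined by their periods, taken up to a common factor. Those of each of the types $D_4^{(1)},\dots,D_8^{(1)},E_6^{(1)},E_7^{(1)},E_8^{(1)}$ are the members of an algebraic family $S(\theta,s)$. Here $\theta$ is a list of ratios of periods, and $s$ is one further parameter.
\item[(S3)] For fixed $\theta$, the surfaces $U(\theta,s)$ are the spaces of initial conditions of a Painlev\'e equation with time $s$. The equation is given on their total space by a regular vector field lifting $\partial/\partial s$, and its flow along any path in the $s$-line that avoids the fixed singularities is a biholomorphism between fibers. The Kodaira--Spencer class of $\partial/\partial s$ for the pairs $(S,Q)$ is not zero. All of the equations I--VI arise in this way, up to rescaling and, for III, replacing the time by a power of it.
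\end{enumerate}

\begin{lemma}\label{lem:nofields}
On a Sakai surface, every regular vector field on $U$ is zero.
\end{lemma}

\begin{proof}
(Compare \cite{STT}.) For such a field $\eta$, we have $\dd(i_\eta\Omega)=c\,\Omega$ with $c$ regular, hence constant. By (S1), $c=0$. The components of $Q$ are independent in $\mathrm{Pic}(S)$, because the kernel of their intersection matrix is spanned by $Q\not\equiv0$. Thus $H^1(U,\CC)=0$. By Grothendieck's comparison theorem, the closed form $i_\eta\Omega$ is the differential of a regular function, and so it vanishes.
\end{proof}

\subsection{The Picard foliations and Serre's surface}\label{sec:serre}
Let $A$ be an elliptic curve. \emph{Serre's surface} $S$ is the projectivization of the non-split extension of $\OO_A$ by itself. It has a section $Q$ with $Q^2=0$ and $\kappa(Q)=0$. The complement $U=S\setminus Q$ is the universal vector extension of $A$, a commutative algebraic group whose action on itself extends to $S$. It contains no complete curves and has no non-constant regular functions. In particular, its regular vector fields are the invariant ones.

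Analytically, $U=H^1_{\mathrm{dR}}(A)/H^1(A,\ZZ)$. When $A$ varies over a curve, the Gauss--Manin connection $\nabla$ induces an algebraic connection on the family of the surfaces $U$ \cite{Buium,Manin}. By the previous paragraph, every other algebraic connection on this family has the form
\begin{equation}\label{eq:GM}
\nabla z=\ell,
\end{equation}
where $\ell$ is a rational $1$-form on the base with values in $H^1_{\mathrm{dR}}$. For Legendre's family, the Kodaira--Spencer map does not vanish, and one component of $z$ can be eliminated from \eqref{eq:GM}. This gives \eqref{eq:picard}. The Picard foliations are thus birationally those defined by \eqref{eq:GM} for this family.

\section{The Iitaka fibration of a non-abundant foliation}\label{sec:iitaka}

Let $\F$ be a minimal, non-abundant foliation on the threefold $X$, with $\kappa\geq1$, and write $K=K_\F$. A nef divisor with $\nu=3$ is big, so $(\kappa,\nu)=(1,2)$.

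Take a resolution $\mu:Y\to X$ on which the Iitaka fibration is a morphism $f:Y\to B$. Let $S$ be a very general fiber, and write $P=\mu^*K$ and $K_{\F_Y}=P+E$. By Iitaka's theorem,
\begin{equation}\label{eq:iitaka}
\kappa(P|_S)=\kappa(K_{\F_Y}|_S)=0.
\end{equation}
For small $\varepsilon>0$, $P-\varepsilon S$ is $\QQ$-linearly equivalent to an effective divisor.

\subsection{Intersection numbers}

\begin{lemma}\label{lem:hodge}
We have $P|_S\not\equiv0$ and $P^2\cdot S=0$. If a divisor $G$ on $Y$ satisfies $P^2\cdot G=0$, then $P\cdot S\cdot G=0$ and $P\cdot G^2\leq0$. This applies to all $\mu$-exceptional divisors.
\end{lemma}

\begin{proof}
Let $H\subset Y$ be a general very ample surface. On $H$, the class $P$ is nef and big, and $S$ is nef and non-zero. Hence $P\cdot S\cdot H>0$. Also, $0=P^3\geq\varepsilon P^2\cdot S\geq0$.

By the Hodge index theorem, the form $(G,G')\mapsto P\cdot G\cdot G'$ has exactly one positive eigenvalue. For this form, $P$ and $S$ are isotropic and orthogonal, and neither is in the kernel. They are thus proportional modulo the kernel, and the form is negative semi-definite on their common orthogonal.
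\end{proof}

\subsection{The independent variable}

\begin{lemma}\label{lem:transverse}
The foliation is not tangent to the fibers of $f$.
\end{lemma}

\begin{proof}
Suppose that it is. By Seidenberg's theorem over $\CC(B)$, we may choose $Y$ so that the foliation induced on $S$ has reduced singularities. Its canonical divisor is $K_{\F_Y}|_S=P|_S+E|_S$. Its Kodaira dimension is zero by \eqref{eq:iitaka}, and its numerical dimension is positive by Lemma~\ref{lem:hodge}. This contradicts McQuillan's theorem that $\kappa=0$ implies $\nu=0$ for reduced foliations on projective surfaces (\cite{McQ}, \cite[Ch.~9]{BGF}).
\end{proof}

Fix a non-constant $t\in\CC(B)$. There is a unique rational vector field $v$ tangent to $\F$ with $v(t)=1$. We use it to define $K$, $P$ and $K_{\F_Y}$ as divisors. Call a subvariety of $Y$ \emph{horizontal} if it dominates $B$. If $\xi$ is a local generator of the foliation, then $v=\xi/\xi(t)$. So $v$ has no horizontal zeros, and its horizontal poles are the tangencies of $\F$ with~$f$.

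Let $D$ be the restriction to $S$ of the polar divisor of $v$, and put $P_S=P|_S=D-E|_S$. By \eqref{eq:iitaka}, $D$ is the only effective $\QQ$-divisor in its $\QQ$-linear equivalence class. Since $P_S$ is $\QQ$-linearly equivalent to an effective divisor, it is itself effective. Together with Lemma~\ref{lem:hodge}, this gives
\begin{equation}\label{eq:PD}
0\neq P_S\leq D,\qquad P_S\text{ is nef and effective},\qquad P_S^2=P_S\cdot D=0,\qquad\kappa(P_S)=0.
\end{equation}

It follows that \emph{only countably many curves of $S$ are orthogonal to $P_S$}. Otherwise some of them would move in an algebraic family. By the Hodge index theorem they would be the fibers of a fibration, and $P_S$ would be a positive combination of fibers, against $\kappa(P_S)=0$.

\subsection{The tangency divisor is invariant}
A non-invariant tangency divisor corresponds to movable algebraic branch points of the solutions. The next result shows that the failure of abundance rules these out. Some care is needed because the Iitaka fibration is not assumed to be a morphism on $X$.

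\begin{proposition}\label{prop:invariant}
Every horizontal component of the polar divisor of $v$ is invariant.
\end{proposition}

\begin{proof}
Let $Z'$ be a non-invariant one. By Lemma~\ref{lem:local}, it is the strict transform of a divisor $Z\subset X$, and we have the section $\tau$ of $N(K+Z)|_Z$. Let $C=\mu(Z'\cap S)$.

We first show that \emph{$\tau$ has no zeros on $C$, and that $K\cdot C=Z\cdot C=0$.} Let $H\subset X$ be a general very ample surface. If $K|_Z\equiv0$, then $K\cdot Z\cdot H=0$ and
\[Z^2\cdot H=(K+Z)\cdot Z\cdot H\geq0,\]
which contradicts the Hodge index theorem on $H$, where $K$ is big. So $P|_{Z'}$ is nef and non-zero. By \eqref{eq:PD}, it is orthogonal to the fibers of $Z'\to B$. On a resolution of $Z'$ it is therefore numerically a positive multiple of a fiber. In particular, $K^2\cdot Z=0$, and
\begin{equation}\label{eq:horizontal}
P\cdot\Gamma>0\quad\text{for every horizontal curve }\Gamma\subset Z'.
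\end{equation}
Lemma~\ref{lem:hodge}, applied to $\mu^*Z$, gives $K\cdot Z^2\leq0$. The zero divisor of $\tau$ has $K$-degree $N\,K\cdot Z^2$, and $K$ is nef. Hence $K\cdot Z^2=0$, and $K$ is trivial on every component of this zero divisor. By \eqref{eq:horizontal}, its preimage in $Z'$ contains no horizontal curve, so it misses $S$. Finally, $K^2\cdot Z=K\cdot Z^2=0$ says that $K$ and $Z$ have degree zero on each component of $C$.

Next, \emph{$f\circ\mu^{-1}$ is holomorphic near $C$.} Let $x\in C$ be a point over which $\mu$ is not an isomorphism. Since $S$ is general, $x$ is a general point of $\mu(\Gamma)$ for one of the finitely many horizontal curves $\Gamma$ in which $Z'$ meets the exceptional locus. By \eqref{eq:horizontal}, $\mu(\Gamma)$ is a curve of positive $K$-degree. If $G$ is an exceptional divisor with center $\mu(\Gamma)$, then $P|_G$ is numerically a positive multiple of the fiber of $G\to\mu(\Gamma)$. As $P\cdot S\cdot G=0$, the map $f$ contracts the components of this fiber. Thus $f$ is constant on the connected set $\mu^{-1}(x)$, and the claim follows from the normality of $X$.

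Near $C$, the function $t$ is now holomorphic, and $K$ is the effective divisor defined on the local covers of Lemma~\ref{lem:local} by $\xi(t)$. Write $K=mZ+R$ there, with $R$ effective and not containing $Z$. No component of $C$ lies in $R$, and $R\cdot C=0$. So $R$ is disjoint from $C$.

By Lemma~\ref{lem:local}, $t|_Z$ extends to a first integral $g$ on a neighborhood of $C$. On the local covers, $\xi(z)$ is a unit and $\xi(t-g)=\xi(t)$ is a unit times $z^m$. Hence $t-g$ is a unit times $z^{m+1}$, and vanishes only on $Z$. Its restriction to $S$ is then a holomorphic function, defined near the compact set $S\cap\mu^{-1}(C)$, which vanishes exactly on that set. Its nearby level sets give uncountably many compact curves in $S$. They are disjoint from the support of $P$, hence orthogonal to $P_S$. This is a contradiction.
\end{proof}

\subsection{The canonical degree of $P_S$}

\begin{proposition}\label{prop:KP}
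We have $K_S\cdot P_S=0$.
\end{proposition}

\begin{proof}
Choose $Y$ so that the polar divisor of $v$ has simple normal crossings. Let $\Delta=D_{\mathrm{red}}$, and let $C$ be a component of $\Delta$. A local generator $\xi$ of $\F_Y$ satisfies $\xi(t)=0$ along $C$, so it is tangent to $S$ there. By Proposition~\ref{prop:invariant}, it is tangent to $C$ and vanishes where $C$ meets $\Delta-C$. It does not vanish identically on $C$, since $S$ is general. We thus have
\begin{equation}\label{eq:section}
H^0\big(C,\,T_C\otimes\OO_C(D-\Delta+C)\big)\neq0.
\end{equation}
By adjunction, $(K_S+\Delta)\cdot C\leq D\cdot C$. Add these inequalities with the coefficients of $P_S$. Since $P_S$ is orthogonal to every component of $D$, we obtain $K_S\cdot P_S\leq0$. If this number were negative, the Riemann--Roch formula would give $\kappa(P_S)\geq1$.
\end{proof}

\section{Identification of the foliation}\label{sec:identification}

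We now prove Theorem~\ref{thm:main}. Let $k$ be an algebraic closure of $\CC(B)$. We regard $S$ as the geometric generic fiber of $f$, and $v$ as a derivation of $k(S)$ extending $\dd/\dd t$. The conclusions of Section~\ref{sec:iitaka} hold for this surface. Every construction below is defined over a finite extension of $\CC(B)$. We make such base changes freely, and remove finitely many points from $B$ when we speak of the family of the surfaces.

\subsection{The fibers}
Contract $(-1)$-curves orthogonal to $P_S$ until there are none left, and keep the names $S$, $P_S$ and $D$ for the images. The former $P_S$ is the pull-back of the new one. Thus \eqref{eq:PD} and Propositions~\ref{prop:invariant} and \ref{prop:KP} remain valid, and $D$ is still the polar divisor of $v$.

\begin{proposition}\label{prop:fibers}
The surface $S$ is a Sakai surface or Serre's surface, and the support of $D$ is that of $Q$.
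\end{proposition}

\begin{proof}
We claim that $K_S\equiv cP_S$ for some $c\in\QQ$. The surface is not $\PP^2$. If it is geometrically ruled, the claim follows from $K_S\cdot P_S=P_S^2=0$ in a lattice of rank two. Otherwise, the $K_S$-negative extremal rays are generated by $(-1)$-curves, on all of which $P_S$ is positive. If $nP_S$ is integral, then $K_S+nP_S$ is nef by the cone theorem. It is orthogonal to $P_S$, and the claim follows from the Hodge index theorem.

In particular, $K_S^2=0$, and the connected components of $P_S$ are multiples of curves of canonical type in the sense of Mumford. If $c\geq0$, then $K_S$ is nef, and a multiple of such a curve is a fiber of an elliptic fibration \cite[Thm.~7.11]{Badescu}. This contradicts $\kappa(P_S)=0$. So $-K_S$ is nef and not numerically trivial. Since $K_S^2=0$, the surface is either rational or geometrically ruled over an elliptic curve.

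\emph{The elliptic case.} Here $S=\PP(V)$ with $V$ semistable. By Atiyah's classification \cite{Atiyah}, we may take $V$ to be indecomposable of degree one, or $\OO\oplus L$ with $\deg L=0$, or the non-split extension of $\OO$ by itself. In the first case, and in the second when $L$ is torsion, a multiple of $-K_S$ defines an elliptic fibration. This is again impossible.

If $L$ is not torsion, the only curves orthogonal to $P_S$ are the two disjoint sections, whose normal bundles are $L^{\pm1}$. One of them appears in $D$ with multiplicity $m>0$. It is invariant, and the argument for \eqref{eq:section} gives a non-zero section of $L^{\pm m}$, a contradiction. So $S$ is Serre's surface. Its only curve orthogonal to $P_S$ is $Q$.

\emph{The rational case.} By Riemann--Roch there is $Q\in|-K_S|$. A multiple of $P_S$ is linearly equivalent to a multiple of $Q$. Hence $\kappa(Q)=0$, the two divisors have the same support, and $S$ is a Sakai surface.

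The components of $D$ not contained in $Q$ are disjoint from it. Their intersection matrix is negative definite, since otherwise a multiple of $Q$ would move. They are thus $(-2)$-curves, and can be contracted to rational double points. Near these points $v$ is regular in codimension one, hence regular, on the normal total space of the contracted family. Its flow preserves the singular locus, so $v$ lifts regularly to the blow-up of this locus. Repeating this, it lifts regularly to the minimal resolution. It therefore has no poles on these curves, and $D$ has no such components.
\end{proof}

So $v$ is regular on the family of the open surfaces $U=S\setminus Q$, and has a pole along $Q$.

\subsection{The Picard foliations}
Suppose that $S$ is Serre's surface over the elliptic curve $A$. By Section~\ref{sec:serre}, the foliation is given by an equation \eqref{eq:GM}. If $A$ were isotrivial, then after a base change $v$ would be the sum of $\partial/\partial t$ and an invariant vector field of $U$ depending on $t$. Both are regular along $Q$, which is impossible. So $A$ has non-constant moduli. After a base change it is Legendre's curve for a non-constant function $s$, and $\F$ is a Picard foliation.

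\subsection{The Painlev\'e foliations}
Suppose that $S$ is a Sakai surface. By Lemma~\ref{lem:nofields}, $v$ is \emph{the only} regular lift of $\partial/\partial t$ to the family of the surfaces $U$. In particular, the family of the surfaces $S$ is not isotrivial. If it were, it would become a product after a base change, and $v$ would be the trivial lift, which has no poles.

The Lie derivative of the relative form $\Omega$ is regular on $U$, so $L_v\Omega=a\,\Omega$ for some $a\in k$. The local flow of $v$ transports any compact $2$-cycle $\gamma_t\subset U_t$ to the nearby fibers, and
\[\frac{\dd}{\dd t}\int_{\gamma_t}\Omega=a(t)\int_{\gamma_t}\Omega.\]
The ratios of the periods are therefore constant. By (S2), $S$ is not of a type $A$, for the family would be isotrivial.

Hence $S\simeq S(\theta,s)$ with $\theta$ and $s$ in $k$. The parameters $\theta$ are constant, being ratios of periods, and $s$ is not. By (S3), the vector field of the corresponding Painlev\'e equation, multiplied by $\dd s/\dd t$, is a regular lift of $\partial/\partial t$ to the family of the surfaces $U$. By uniqueness it is $v$. This proves Theorem~\ref{thm:main}. \qed

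\section{The birational invariants of the Painlev\'e and Picard foliations}\label{sec:converse}

Let $\F$ be a Painlev\'e or a Picard foliation, on any normal projective model $X$. We first construct pluricanonical sections. This requires control of all the divisors that may lie over the fixed singularities. For a prime divisor $G$ on any model, we write $|\varphi|=\exp(-\ord_G\varphi)$.

\subsection{The regular fixed singularities}
The following lemma rests on the leading term of the classical asymptotics at these points; see \cite{Jimbo}.

\begin{lemma}\label{lem:regular}
For \textup{III} and \textup{V}, every prime divisor over $s=0$ is invariant. For \textup{VI} and for the Picard foliations, so is every prime divisor over $s=0$, $1$ or $\infty$.
\end{lemma}

\begin{proof}
The leaves crossing a non-invariant divisor over one of these points form an open set of solutions that are finitely branched there. A power of the monodromy around the point is then the identity on an open subset of $U$, hence on all of $U$. It suffices to show that this monodromy has infinite order.

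For \eqref{eq:GM}, it is an affine map. Its linear part is a non-zero power of the local monodromy of Legendre's family, which has infinite order.

For the Painlev\'e equations at $s=0$, put $y=u$ in III, $y=1+s^{1/2}u$ in V, and $y=s^{1/2}u$ in VI. In each case the equation becomes
\[s\,u'=pu,\qquad s\,p'=O(|s|^{1/2}),\]
uniformly for $(u,p)$ in compact subsets of $\CC^*\times\CC$. As $\varepsilon\to0$, the $2n$-th power of the monodromy along $|s|=\varepsilon$ therefore tends to $(u,p)\mapsto(e^{4\pi\mathrm{i}np}u,p)$, which is not the identity. The points $1$ and $\infty$ of VI are exchanged with $0$ by the usual changes of variables, which only alter the parameters.
\end{proof}

\subsection{The irregular fixed singularities}
Put $\omega=\dd s$ for I, II and IV, and $\omega=\dd s/s$ for III and V. The next lemma is an algebraic counterpart of Boutroux's rescaling \cite{Boutroux}. Its proof uses the Newtonian forms of the equations, for which see \cite{Takasaki}.

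\begin{lemma}\label{lem:irregular}
For \textup{I--V}, every prime divisor $G$ over $s=\infty$ is invariant, and $\omega$ vanishes along it as a section of $K_\F$.
\end{lemma}

\begin{proof}
At the generic point of $G$, let $\xi$ generate the vector fields that are tangent both to $\F$ and to $G$. Let $w$ be the field tangent to $\F$ with $\omega(w)=1$, and put $\rho=|w/\xi|$.

It suffices to prove that $\rho>1$. Indeed, if $G$ is not invariant, then $|\xi(s)|=|s|$, and so $\rho\leq1$. If it is invariant, then $\xi$ generates $\F$ and $|\omega(\xi)|=1/\rho$.

Suppose that $\rho\leq1$. The lattice of logarithmic $1$-forms along $G$ defines a norm on rational $1$-forms, with $|\dd\varphi|\leq|\varphi|$. The field $w$ is logarithmic along $G$. So, for all functions $\varphi$ and forms~$\eta$,
\[|w(\varphi)|\leq|\varphi|,\qquad|\eta(w)|\leq|\eta|,\qquad|L_w\eta|\leq|\eta|.\]
These inequalities persist in finite extensions of the function field.

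Each equation may be written as $w^2(q)=F(q,s)$, with $\dd q$ and $F$ algebraic. The non-zero form $\eta=\dd q-w(q)\,\omega$ satisfies the variational equation $L_w^2\eta=F_q\,\eta$. Therefore
\begin{equation}\label{eq:bounds}
|F|\leq|\dd q|,\qquad|F_q|\leq1.
\end{equation}

For I--IV, we have the following data, where $R$ is a Laurent polynomial in $y$:
\[
\begin{array}{c|c|c|l}
 & q & F & R\\ \hline
\mathrm{I} & y & qR & 6y+sy^{-1}\\
\mathrm{II} & y & qR & 2y^2+s+\alpha y^{-1}\\
\mathrm{III} & \log y & R & s(\alpha y+\beta y^{-1})+s^2(\gamma y^2+\delta y^{-2})\\
\mathrm{IV} & y^{1/2} & qR & \frac14(y+2s)(3y+2s)-\alpha+\frac12\beta y^{-2}
\end{array}
\]
In all four cases, \eqref{eq:bounds} gives $|R|\leq1$ and $|yR_y|\leq1$. Let $M$ be the largest absolute value of a term of $R$. Since $|s|>1$, we have $M>1$; for III this uses the conditions on the parameters. At most two powers of $y$ attain $M$, except in IV when $|y|=|s|$. In that case the dominant part is $\frac14(y+2s)(3y+2s)$. The dominant part thus never has a multiple non-zero root. Hence $\max(|R|,|yR_y|)=M>1$, a contradiction.

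For V, put $z=y^{1/2}$ and $q=\log\frac{z-1}{z+1}$. Then
\[F=(z^2-1)(\alpha z+\beta z^{-3})+\frac{\gamma sz}{z^2-1}+\frac{\delta s^2z(z^2+1)}{(z^2-1)^2},\qquad F_q=\frac{z^2-1}{2}F_z.\]
The change $z\mapsto1/z$ preserves the form of the equation and the parameter $\delta$, so we may assume that $|z|\leq1$. There are three cases, each of which contradicts \eqref{eq:bounds}.
\begin{itemize}
\item If $|z^2-1|<1$, the last term dominates, and $|F|>1\geq|\dd q|$.
\item If $|z|=|z^2-1|=1$, the dominant part of $F/s^2$ is $\delta z(z^2+1)/(z^2-1)^2$. Its zeros are simple, so $\max(|F|,|F_q|)=|s|^2$.
\item If $|z|<1$, the dominant part of $F$ is $\delta s^2z-\beta z^{-3}$, so $\max(|F|,|zF_q|)\geq|s^2z|$. But here $|\dd q|\leq|z|$. \qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:converse}}
We first show that \emph{$\kappa(K_\F)\geq1$ on every model.} A logarithmic $1$-form is regular, as a section of $K_\F$, along every invariant divisor. For VI and for the Picard foliations, Lemma~\ref{lem:regular} thus shows that $\dd s/s$ and $\dd s/(s-1)$ are sections of $K_\F$. For I--V, Lemmas~\ref{lem:regular} and \ref{lem:irregular} show that $\omega$ is a section of $K_\F$ that vanishes along the poles of $s$. Then $\omega^m$ and $s\,\omega^m$ are sections of $mK_\F$ for large $m$. In each case, the ratio of the two sections is not constant.

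Now let $X$ be a minimal model. Take a resolution $\mu:Y\to X$ with a morphism $f:Y\to B$ whose generic fiber dominates the Sakai or Serre surface of the equation. Let $S$ be a general fiber of $f$, let $P=\mu^*K_\F$, and let $v$ be the field tangent to $\F$ with $v(s)=1$.

The horizontal poles of $v$ lie over $Q$ or over finitely many points of $U$. A section of $mK_{\F_Y}$ has the form $\varphi\,\dd s^m$, with $\varphi$ regular on the generic fiber away from these poles. Such a $\varphi$ is regular on $U$, and so belongs to $\CC(B)$. Hence $\kappa(\F)=1$, the Iitaka fibration is $f$, and $\nu(\F)\in\{1,2\}$.

Suppose that $\nu(\F)=1$. For $H$ ample and $\varepsilon$ small,
\[0=P^2\cdot H\geq\varepsilon P\cdot S\cdot H\geq0.\]
By the Hodge index theorem, $P$ is numerically a positive multiple of $S$. So $f$ is constant on the fibers of $\mu$ and descends to $X$. On a general fiber of $X\to B$, the polar divisor of $v$ is effective and numerically trivial, hence zero. The flow of $v$ thus identifies nearby fibers of $X$. Consequently, the biholomorphisms $U_b\to U_{b'}$ given by the equation are birational, and so they are algebraic isomorphisms.

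For a Picard foliation this is absurd, since $U_b$ determines its Albanese variety, whose modulus varies.

For a Painlev\'e foliation, resolve the birational map between the Sakai surfaces by morphisms $p:W\to S_b$ and $p':W\to S_{b'}$ that are isomorphisms over the open parts. Write
\[K_W=-p^*Q_b+N=-p'^*Q_{b'}+N',\]
with $N$ and $N'$ effective and supported on the full exceptional loci. Both $p^*Q_b$ and $p'^*Q_{b'}$ are orthogonal to every curve in the complement of the open part, and thus so is $N-N'$. The negativity lemma, applied to $p$ and to $p'$, gives $N=N'$. The two morphisms contract the same curves, and $(S_b,Q_b)\simeq(S_{b'},Q_{b'})$ for all $b'$ near $b$. This contradicts the non-vanishing of the Kodaira--Spencer class in (S3).

We conclude that $\nu(\F)=2$. \qed

\end{document}
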